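\documentclass[a4paper]{article}
\usepackage[hidelinks]{hyperref}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Tor}{\mathbb T}
\newcommand{\I}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Cs}{\mathcal S}
\newcommand{\Duh}{\mathcal I}
\newcommand{\Dc}{\mathcal D}
\newcommand{\kC}{\mathsf C}
\newcommand{\kS}{\mathsf S}
\newcommand{\dM}{\mathsf d_M}
\newcommand{\lin}{\Phi^{\mathrm{lin}}}
\newcommand{\les}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Law}{Law}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
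\newtheorem{remark}[theorem]{Remark}

\title{Invariance of the $\phi^4_3$ measure under the nonlinear wave equation on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a global flow for the renormalized defocusing cubic wave equation on $\R^3$ that preserves the infinite-volume $\phi^4_3$ Gibbs measure. The result holds for every coupling constant, every mass, and every weak limit of periodic measures. The flow propagates at speed at most one. It is unique among solutions whose laws are dominated by the Gibbs measure and whose renormalized nonlinearity converges at a polynomial rate. The proof does not use the periodic wave theory. We obtain stationary solutions by compactness, and use their one-time laws to show that the initial data determine them.
\end{abstract}

\section{Introduction}

Bourgain \cite{Bo94,Bo96} showed that a Gibbs measure can take the place of a conservation law in the global theory of a dispersive equation. For the defocusing cubic wave equation
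\begin{equation}\label{eq:nlw}\tag{NLW}
\partial_{tt}u+(1-\Delta)u=-N(u),\qquad N(u)=\lambda u^3-\infty\cdot u,
\end{equation}
this programme has been carried out on $\Tor^2$ \cite{Bo99,OT}, on $\R^2$ \cite{BL,OTWZ}, and on $\Tor^3$ \cite{BDNY}. Barashkov and Laarne \cite{BL} asked whether their theorem on the plane extends to $\R^3$. We show that it does.

Let $A=1-\Delta$, let $G$ be its Green function on $\R^3$, and let $u_{\le M}=P_{\le M}u$ be a smooth Fourier cutoff at dyadic frequency $M$. For $\lambda>0$ and $m\in\R$, the nonlinearity is the limit of
\begin{equation}\label{eq:NM}
N_M(u)=\lambda\,\wick{u_{\le M}^3}+(c_M+m)u_{\le M},\qquad
c_M=6\lambda^2\int_{\R^3}G_{\le M}^3\dd x .
\end{equation}
Wick powers are taken with respect to the Gaussian free field (GFF) with covariance $A^{-1}$. The constant $c_M$ diverges logarithmically.

\begin{theorem}[Global existence and uniqueness]\label{thm:main}
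Fix $\lambda>0$ and $m\in\R$. Let $\mu$ be any weak limit of the periodic $\phi^4_3$ measures as the period tends to infinity, and let $\vec\mu$ be the product of $\mu$ and white noise. There are measurable maps $\Phi_t$, $t\in\R$, with the following properties.
\begin{enumerate}
\item For $\vec\mu$-almost all $\vec u_0$, the path $(u,\partial_tu)(t)=\Phi_t\vec u_0$ is a global mild solution of \eqref{eq:nlw} on $\R^3$, where $N(u)=\lim N_M(u)$ in the sense of space-time distributions. For all $\eps,\alpha>0$ and $\rho=\jb x^{-\alpha}$ we have $u\in C(\R;\Cc^{-1/2-\eps}(\rho))$, and $u$ differs from the linear solution by an element of $C(\R;\Cc^{-\eps}(\rho))$.
\item Each $\Phi_t$ preserves $\vec\mu$, and $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost everywhere.
\item This solution is regular in the sense of Definition~\ref{def:regular}. Every regular solution satisfies $\vec u(t)=\Phi_t\vec u(0)$ almost surely.
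\item The restriction of $u$ to the cone $\{|x-x_0|<R-|t|\}$ is a measurable function of the restriction of $\vec u_0$ to $B(x_0,R)$.
\end{enumerate}
\end{theorem}

\begin{definition}[Regular solution]\label{def:regular}
A random continuous path $\vec u=(u,p)$ of pairs of tempered distributions, with $p=\partial_tu$, is a \emph{regular solution} if for every $T$ there are $C,\gamma,k>0$ such that the following hold for $|t|\le T$.
\begin{enumerate}
\item $\Law(\vec u(t))\le C\vec\mu$.
\item For all $M$ and all Schwartz functions $h$, the residual
\[
e_M(t)=p(t)-p(0)+\int_0^t\big(Au+N_M(u)\big)\dd s
\]
satisfies $\norm{\jb{e_M(t),h}}_{L^2(\mathbb P)}\le CM^{-\gamma}\norm h_{W^{k,1}}$.
\end{enumerate}
\end{definition}

No stochastic expansion of the solution is assumed in this definition. The core of the article is the following local statement.

\begin{theorem}[Uniqueness in light cones]\label{thm:unique}
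If two regular solutions on the same probability space have almost surely the same data on $B(x_0,R)$, then they almost surely agree on $\{|x-x_0|<R-|t|\}$.
\end{theorem}

On the plane, one reduces to the torus by finite speed of propagation. The flow on $\Tor^3$ is constructed as a limit of Fourier-truncated flows, which are nonlocal, so this reduction is not directly available. We argue as follows instead.
\begin{enumerate}
\item Up to an arbitrarily small power of the frequency, polynomials of low degree have the same size under $\mu$ as under the GFF, apart from one explicit cumulant term.
\item Since the law of a regular solution is controlled at every time, this bounds time averages of its Wick powers. High frequencies turn out to exert only a small force on low frequencies.
\item The difference of two regular solutions solves a linear equation. Combining operator bounds with the previous step improves its regularity from $H^{-\eps}$ to $H^{1/2-\eps}$.
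\item At this regularity the difference is paracontrolled, and a Volterra argument shows that it vanishes.
\item A stationary regular solution exists by a vanishing viscosity argument. Uniqueness makes it a function of its data.
\end{enumerate}

\subsection{The \texorpdfstring{$\phi^4$}{phi4} measure}

The periodic $\phi^4_3$ measure is the invariant measure of the stochastic quantization equation $\partial_s\varphi+A\varphi=-N(\varphi)+\sqrt2\xi$ on a torus. This equation was solved locally in \cite{Ha,CC} and globally in \cite{MW}. Bounds independent of the volume were proved in \cite{GH19,MoW}, and the dynamics on $\R^3$ is studied in \cite{DHYZ}. A change of regularization shifts $m$ by a constant, and we use the normalization \eqref{eq:NM}. The periodic measures are tight and may have several limit points. We make no high-temperature assumption.

\subsection{Previous literature and extensions}

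The closest results are those of Barashkov and Laarne \cite{BL} and of Oh, Tolomeo, Wang and Zheng \cite{OTWZ} on $\R^2$, and that of Bringmann, Deng, Nahmod and Yue \cite{BDNY} on $\Tor^3$. The article \cite{OTWZ} treats the damped and forced equation with any odd power. On $\R^3$, invariance was known in the radial setting \cite{Xu}, where no renormalization is needed.

We use no theorem of \cite{BDNY}, but we use several ideas that appear there and in \cite{Br,GKO,DNY}. These are the parabolic representation of the data, the paracontrolled ansatz with a separate resonant term, the sine cancellation, and random tensor estimates. Our uniqueness class is modelled on regular Lagrangian flows \cite{DL,AF} and on energy solutions \cite{GJ}. Stationary solutions by compactness go back to \cite{AC}, and the viscous estimate in Section~\ref{sec:global} is that of Kipnis and Varadhan \cite{KV}. The iterated Poincar\'e inequality in Section~\ref{sec:sq} is in the spirit of \cite{LOTT}.

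\begin{remark}
Uniqueness is proved only among regular solutions. We do not show that sharply truncated flows converge to $\Phi_t$, and we do not consider the Schr\"odinger equation.
\end{remark}

\subsection{Outline and notation}

Sections~\ref{sec:spaces} and~\ref{sec:sq} collect the analytic and probabilistic tools. Time averages are estimated in Section~\ref{sec:avg}. We prove Theorem~\ref{thm:unique} in Section~\ref{sec:unique} and Theorem~\ref{thm:main} in Section~\ref{sec:global}.

\begin{itemize}
\item $J,K,L,M,\Lambda\ge1$ are dyadic, and powers of them are rounded to dyadic numbers. $P_{\le M}$ has symbol $\varrho(\xi/M)$, where $\varrho$ is smooth, radial, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.
\item $\dM$ denotes an expression with cutoff $M$ minus the same expression with cutoff $M/2$. The latter is zero if $M=1$. We put $f_M=P_Mf=\dM f_{\le M}$, $W^n_M(u)=\dM\wick{u^n_{\le M}}$ and $D_M=\dM N_M$.
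\item $a\les b$ means $a\le C_\eps\Lambda^\eps b$ for every $\eps>0$, where $\Lambda$ is the largest frequency parameter present. In pathwise bounds $C_\eps$ is random and almost surely finite.
\item A term is \emph{negligible} if it is $O(\Lambda^{-n})$ for every $n$. Cutoffs $\chi\in C_c^\infty(\R\times\R^3)$ move frequencies by at most $\Lambda^\eps$, and projections at frequency at least $\Lambda^\eps$ move supports by $o(1)$, up to negligible terms. We drop such terms.
\item $\norm\cdot_q$ is the $L^q$ norm in probability, for arbitrary $q<\infty$. Moment bounds give pathwise $\les$ bounds by Borel--Cantelli. For suprema over $(t,x)$ we first use Sobolev embedding with large $q$.
\item $\Cc^s(\rho)$ is the weighted H\"older--Besov space, and $\vec\nu$ is the product of the GFF and white noise. We omit powers of $2\pi$.
\end{itemize}

\section{Fourier restriction spaces}\label{sec:spaces}

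Let $\Cc_t=\cos(t\jb\nabla)$, $\Cs_t=\sin(t\jb\nabla)/\jb\nabla$ and $\lin_t(u,p)=\Cc_tu+\Cs_tp$. We write $\kC(t,x)$ for the kernel of $\Cc_tA^{-1}$, so that $\kS=-\partial_t\kC$ is the kernel of $\Cs_t$. We also put $k\star f(t)=\int_{-\infty}^tk(t-s)*f(s)\dd s$ and $\Duh f=\kS\star f$.

The space $X^{s,b}$ has norm $\norm{\jb\xi^s\jb{|\tau|-\jb\xi}^b\hat f}_{L^2}$, and the last bracket is called the modulation. We abbreviate
\[
X=X^{1/2,b},\qquad X'=X^{-1/2,-b},\qquad b<1/2 .
\]
A bound with $\les$ in these spaces is claimed for $b$ close enough to $1/2$, depending on $\eps$. On modulations at most $\Lambda^C$ we may therefore compute as if $b=1/2$. Larger modulations are always handled by the factor $\jb{|\tau|-\jb\xi}^{-b}$ and crude polynomial bounds.

We use the following standard facts \cite[Section~2.6]{Tao}. Multiplication by a cutoff is bounded on $X^{s,b}$. For forcings with bounded time support, $\chi\Duh$ maps $X^{s-1,-b}$ to $X^{s,1-b}$. If $|b|<1/2$, the indicator $\I_I$ of a time interval is bounded on $X^{s,b}$, and for $b'>b$ it maps $X^{s,b'}$ to $X^{s,b}$ with norm $O(|I|^\kappa)$, $\kappa>0$. Finally,
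\begin{equation}\label{eq:trivial}
\norm{P_K(Yf_L)}_{X'}\lesssim(KL)^{-1/2}\norm Y_{L^\infty}\norm f_X .
\end{equation}

Let $\sigma_M=\sum_\pm\delta(\tau\mp\jb\xi)\jb\xi^{-2}\I_{\jb\xi\simeq M}$, and let $\sigma$ be the sum of these measures over $M\le\Lambda$. Then $|\hat\kC_M|\lesssim\sigma_M$ and $|\hat\kS_M|\lesssim M\sigma_M$.

\begin{lemma}[Convolutions]\label{lem:conv}
For $J\le L\le M$,
\[
\sigma_M*\sigma_L\lesssim\frac1{M(|\tau|+|\xi|)},\qquad
\sigma_M*\sigma_L*\sigma_J\lesssim\frac1M .
\]
Both are supported in $|\tau|+|\xi|\lesssim M$.
\end{lemma}
\begin{proof}
In the variables $E_1=\jb\eta$ and $E_2=\jb{\xi-\eta}$ we have $\mathrm d\eta=2\pi|\xi|^{-1}E_1E_2\dd E_1\dd E_2$. The first density is thus at most a constant times $|\xi|^{-1}\int(E_1E_2)^{-1}\dd E_2$, over a set of length $O(L)$. This gives $(M|\xi|)^{-1}$.

Now let $|\tau|>2|\xi|$. Since $|E_1-E_2|\le|\xi|$, we have $|\tau|=E_1+E_2$ and $L\simeq M$. The set then has length $O(|\xi|)$, which gives $M^{-2}$. The second bound follows from the first and $\int_{|\eta|\lesssim J}|\xi-\eta|^{-1}\dd\eta\lesssim J^2$.
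\end{proof}

The next lemma contains the cancellation that produces the constant $c_M$. For a test function $h$ we define
\begin{equation}\label{eq:ell}
\ell_Mh(s)=(\dM c_M)h(s)-18\lambda^2\int_s^\infty\dM[\kC_{\le M}^2\kS_{\le M}](t-s)*h(t)\dd t .
\end{equation}

\begin{lemma}[Sine cancellation]\label{lem:sine}
Let $I$ be a bounded time interval and $\mathcal F_x$ the spatial Fourier transform. Uniformly in $\zeta$, and for $h$ supported in $I\times\R^3$,
\begin{align}
\norm{\mathcal F_x\dM[\kC_{\le M}\kS_{\le M}](\cdot,\zeta)}_{L^2(I)}&\les M^{-1/2},\label{eq:sine1}\\
\norm{\mathcal F_x[\kC_{\le M}P_L\kS_{\le M}](\cdot,\zeta)}_{L^2(I)}&\les L^{-1/2}+\min(1,\jb\zeta/L),\label{eq:sine2}\\
\norm{\ell_Mh}_{L^2(I;H^{-1})}&\les\min\big(\norm h_{L^2H^{-1}},M^{-1/2}\norm h_{H^1_{t,x}}\big).\label{eq:sine3}
\end{align}
\end{lemma}
\begin{proof}
We have $2\kC_{\le M}\kS_{\le M}=-\partial_t\kC^2_{\le M}$. By Lemma~\ref{lem:conv}, the space-time Fourier transform in \eqref{eq:sine1} is $\les1/M$ and is supported in $|\tau|\lesssim M$. Plancherel's theorem gives \eqref{eq:sine1}.

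The function in \eqref{eq:sine2} is bounded by $\int_{\jb\xi\simeq L}\jb\xi^{-1}\jb{\zeta-\xi}^{-2}\dd\xi\lesssim1$. For $|\zeta|\ll L$ we symmetrize the cutoffs under $\xi\leftrightarrow\zeta-\xi$. They are even, so this costs $O(|\zeta|/L)$. The symmetrized term is a time derivative, and the previous argument applies.

Next, $3\kC_{\le M}^2\kS_{\le M}=-\partial_t\kC_{\le M}^3$. The Fourier transform of the kernel in \eqref{eq:ell} is therefore $\les1$ and supported in $|\tau|\lesssim M$. Restricting the kernel to a time interval costs a factor $\log M$. This gives the first bound in \eqref{eq:sine3}. Integration by parts in $t$ gives
\[
\ell_Mh(s)=(\dM c_M)h(s)-6\lambda^2\,\dM G^3_{\le M}*h(s)-6\lambda^2\int_s^\infty\dM\kC^3_{\le M}(t-s)*\partial_th(t)\dd t .
\]
The first two terms form a multiplier that vanishes at $\xi=0$. It is $\les|\xi|/M$, because $\int|x|\,|\dM G_{\le M}^3|\dd x\les1/M$. The kernel in the last term has $L^2_t$ norm $\les M^{-1/2}$ at each spatial frequency, by Lemma~\ref{lem:conv}.
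\end{proof}

\section{Stochastic quantization}\label{sec:sq}

\subsection{Coupling of the \texorpdfstring{$\phi^4$}{phi4} measure and the GFF}

Let $Z$ be the stationary solution of $(\partial_s+A)Z=\sqrt2\xi$, and let $Z^{(j)}$ be the stationary solution of $(\partial_s+A)Z^{(j)}=\wick{Z^j}$. We write $\prec$ and $\circ$ for the paraproduct and the resonant product. The usual enhanced noise is
\[
\mathfrak X=\big(Z,\ \wick{Z^2},\ Z^{(2)},\ Z^{(3)},\ Z\circ Z^{(3)},\ \wick{Z^2}\circ Z^{(2)}-\beta,\ \wick{Z^2}\circ Z^{(3)}-3\beta Z\big),
\]
where $\beta$ is the divergent expectation of $\wick{Z^2}\circ Z^{(2)}$. Suppose that
\begin{equation}\label{eq:ansatz}
\psi=-\lambda Z^{(3)}+H,\qquad H=-3\lambda\,\psi\prec Z^{(2)}+H^\sharp .
\end{equation}
Paracontrolled calculus \cite{CC,MW,GH19} gives a continuous polynomial map $\mathcal N(\mathfrak X,H,H^\sharp)$ between weighted H\"older--Besov spaces. It is defined for $H\in\Cc^{1-\kappa}$ and $H^\sharp\in\Cc^{1+\kappa'}$, when $\kappa$ and the loss of regularity in $\mathfrak X$ are small compared to $\kappa'$. On smooth data it equals
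\[
3\lambda\wick{Z^2}\psi+3\lambda Z\psi^2+\lambda\psi^3+9\lambda^2\beta(Z+\psi).
\]
The following known facts are all that we import about $\mu$.

\begin{theorem}[Parabolic stochastic quantization]\label{thm:sq}
The measure $\mu$ is translation invariant. There is a stationary process $\varphi=Z+\psi$ with $\Law(\varphi(s))=\mu$, independent of the future increments of the noise, such that:
\begin{enumerate}
\item \eqref{eq:ansatz} holds. For some $\kappa'>0$, every $\kappa>0$ and a polynomial weight $\rho$, the norms $\norm{H(s)}_{\Cc^{1-\kappa}(\rho)}$ and $\norm{H^\sharp(s)}_{\Cc^{1+\kappa'}(\rho)}$ have all moments.
\item $(\partial_s+A)\varphi=-N+\sqrt2\xi$, where $N=\lambda\wick{Z^3}+\mathcal N(\mathfrak X,H,H^\sharp)+m\varphi$.
\item The law of $\varphi$ is invariant under time reversal. For smooth cylinder functions $f$ with bounded derivatives,
\[
\E|f(\varphi(s))-f(\varphi(0))|^2\le2|s|\,\E_\mu\norm{\nabla f}_{L^2}^2 .
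\]
\end{enumerate}
\end{theorem}

On a torus, the first two statements are the paracontrolled solution theory of \cite{CC,MW}. The a priori bounds of \cite{GH19,MoW} make them uniform in the period; see also \cite[Section~2]{DHYZ}. The third holds for the reversible lattice dynamics, which converge to the periodic process \cite{HM,ZZ1,ZZ2}. All three pass to the weak limit.

\subsection{Comparison with the GFF}

Put $\tilde Z=Z(0)-\lambda Z^{(3)}(0)$, so that $\tilde Z+H(0)$ has law $\mu$. The odd cumulants of $\tilde Z$ vanish by symmetry. Let $\kappa_4$ be its fourth cumulant.

\begin{lemma}[Cumulants]\label{lem:cum}
The spectral density of $\tilde Z$ is $\jb\xi^{-2}+r(\xi)$, where $0\le r(\xi)\lesssim\jb\xi^{-4}\log(2+|\xi|)$. On $\sum\xi_i=0$ we have $|\hat\kappa_4|\lesssim\prod_{i=1}^4\jb{\xi_i}^{-2}$.
\end{lemma}
\begin{proof}
The fields $Z$ and $Z^{(3)}$ are uncorrelated, and
\[
r(\xi)\simeq\jb\xi^{-2}\int_{\eta_1+\eta_2+\eta_3=\xi}\frac{\prod_i\jb{\eta_i}^{-2}}{\jb\xi^2+\sum_i\jb{\eta_i}^2}.
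\]
This gives the first claim. The cumulant is a sum over connected diagrams with one to four cubic vertices. Bound each covariance of $Z$ by its equal-time value, and then integrate the heat kernels in time. Each external leg gives $\jb{\xi_i}^{-2}$. Since $G\ge0$, the remaining factor is at most the integral of $\prod G(x_a-x_b)$ over all vertices but one. The graphs that occur are a point, a double edge, a triangle with one double edge, a square with two opposite double edges, and the complete graph on four vertices. All these integrals converge, because $G\lesssim e^{-|x|}/|x|$.
\end{proof}

A polynomial $F(\vec u)$ with values in a Banach space $B$ is \emph{tame at scale $\Lambda$} if it depends only on frequencies $\lesssim\Lambda$ and, for every $n$, its multilinear parts are bounded by $C_n\Lambda^C\prod_i\norm{\jb x^{-n}\vec u_i}_{L^2}$. Here $C$ is independent of $n$. All polynomials below are tame. They are built from normalized compactly supported test functions, frequency projections, and the linear flow for bounded times.

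\begin{lemma}[Gaussian comparison]\label{lem:compare}
If $F$ is tame at scale $\Lambda$ and has degree at most five, then up to a negligible term
\[
\norm F_{L^q(\vec\mu;B)}\les\norm F_{L^2(\vec\nu;B)}+\norm{\jb{D^4F,\kappa_4}}_{L^2(\vec\nu;B)} .
\]
The last term is absent if the degree is at most three.
\end{lemma}
\begin{proof}
Let $T=\varrho(x/\Lambda^\eps)P_{\le C\Lambda}$. By tameness we may apply $T$ to any argument of $F$ or of its derivatives, at negligible cost. Put $\vec u_a=(\tilde Z+aH(0),p)$ for $a\in[0,1]$, with $p$ an independent white noise. Let $\vec g,\vec g_1,\dots$ be independent samples of $\vec\nu$, whose Cameron--Martin space is $\mathcal H=H^1\times L^2$. We claim that
\begin{equation}\label{eq:poincare}
\norm{F(\vec u_a)-\E F(\vec u_0)}_{q}\les\sup_{a'}\big\|\,\norm{DF(\vec u_{a'})\vec g}_{L^2(\vec g;B)}\big\|_{2q}.
\end{equation}

Any linear map $\mathsf L$ satisfies $\norm{\mathsf Lh}_B\le\norm h_{\mathcal H}\norm{\mathsf L\vec g}_{L^2(\vec g;B)}$. By Theorem~\ref{thm:sq}, all moments of $\norm{TH(0)}_{H^1}$ are bounded by an arbitrarily small power of $\Lambda$. Integrating the derivative in $a$ therefore bounds $F(\vec u_a)-F(\vec u_0)$.

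To $F(\vec u_0)$ we apply Pisier's inequality \cite{Pi}. It states that $\norm{f-\E f}_q\le\frac\pi2\norm{Df(\omega)\omega'}_q$ for a Banach-valued function $f$ of a Gaussian $\omega$, where $\omega'$ is an independent copy. The derivative of $\tilde Z$ in a direction $\eta\in L^2_{s,x}$ is
\[
\Xi(0)-3\lambda\int_0^\infty e^{-sA}\big(\wick{Z^2}\,\Xi\big)(-s)\dd s,\qquad\Xi=\sqrt2(\partial_s+A)^{-1}\eta .
\]
For any $2\le j<\infty$, the function $\Xi$ is bounded in $L^j_sH^{1+2/j}$ and in $C_sH^1$. Since $\wick{Z^2}\in\Cc^{-1-}$ with a polynomial weight, the product lies in weighted $L^j_sH^{-1-}$. The integral then lies in weighted $H^{1-2/j-}$. Taking $j$ large, we see that $TD\vec u_0$ maps into $\mathcal H$ with a norm whose moments are bounded by an arbitrarily small power of $\Lambda$. Conditionally on $\omega$, the covariance of $DF(\vec u_0)TD\vec u_0\,\omega'$ is dominated by the square of this norm times that of $DF(\vec u_0)\vec g$. This proves \eqref{eq:poincare}.

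We iterate \eqref{eq:poincare}, viewing $DF(\cdot)\vec g$ as a polynomial with values in $L^2(\vec g;B)$. The result is
\[
\norm F_{L^q(\vec\mu;B)}\les\sum_k\big\|\E[D^kF(\vec u_0)](\vec g_1,\dots,\vec g_k)\big\|_{L^2(B)} .
\]
By the moment--cumulant formula, $\E D^kF(\vec u_0)$ is a combination of the tensors $\E_{\vec\nu}D^{k+2i}F$ contracted $i$ times with $r$. For $k\le1$ there is also one contraction with $\kappa_4$, which gives the last term in the statement.

Bernstein's inequality for the trigonometric polynomial $F(\vec g\cos\theta+\vec g_1\sin\theta)$ gives $\norm{DF(\vec g)\vec g_1}_{L^2(B)}\lesssim\norm F_{L^2(\vec\nu;B)}$. Iterating this bounds each tensor $\E_{\vec\nu}D^jF$, evaluated at independent Gaussians, by $\norm F_{L^2(\vec\nu;B)}$. By Cauchy--Schwarz, a contraction with $r$ costs at most the Hilbert--Schmidt norm of $TrT^*$ relative to $\mathcal H$. Its square is $\lesssim\Lambda^{3\eps}\int\jb\xi^4r^2\dd\xi\lesssim\Lambda^{3\eps}$.
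\end{proof}

Under the GFF, the spectral densities of $W^2_M$, $\wick{u_{\le M}^2}$ and $\wick{u^3_{\le M}}$ are bounded by constants times $1/M$, $1/\jb\xi$ and $\log 2M$. We obtain the following.

\begin{corollary}[Fixed-time bounds]\label{cor:static}
Under $\vec\mu$, for localized test functions $h$,
\[
\norm{\jb{h,u_{\le M}}}_q\les\norm h_{H^{-1}},\quad
\norm{\jb{h,W_M^2(u)}}_q\les M^{-1/2}\norm h_{L^2},\quad
\norm{\jb{h,N_M(u)}}_q\les\norm h_{L^2}.
\]
The same bounds hold with $\lin_t\vec u$ in place of $u$, for bounded $t$.
\end{corollary}

\subsection{Integration by parts}

The qualitative form of the next lemma is due to Gubinelli and Hofmanov\'a \cite[Section~6]{GH21}. We need a rate.

\begin{lemma}[Integration by parts]\label{lem:ibp}
There are $\gamma,k>0$ such that, for cylinder functions $f$ as above and Schwartz functions $h$,
\[
\big|\E_\mu[\partial_hf-f\,\jb{Au+N_M(u),h}]\big|\lesssim\norm h_{W^{k,1}}\big(M^{-63/64}\norm{\nabla f}_2+M^{-\gamma}\norm f_2\big).
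\]
\end{lemma}
\begin{proof}
By translation invariance and a partition of unity we may take $h$ supported in a unit ball and normalized. Apply $\mathcal N$ to the data built from $Z_{\le M}$, $\wick{Z^2_{\le M}}$, $Z^{(j)}_{\le M}$ and $H_{\le M}$. The corresponding constant is
\[
\beta_M=2\int_{\xi_1+\xi_2+\xi_3=0}\frac{\prod_i\varrho(\xi_i/M)}{\jb{\xi_1}^2\jb{\xi_2}^2\sum_i\jb{\xi_i}^2}=\frac23\int G_{\le M}^3\dd x,
\]
by symmetrization. Hence $9\lambda^2\beta_M=c_M$, and the value of $\mathcal N$ is $N_M(\varphi)-\lambda\wick{Z_{\le M}^3}-m\varphi_{\le M}$.

These data converge at a polynomial rate in slightly weaker norms, with all moments. For $H$ this is clear. The new remainder differs from $H^\sharp_{\le M}$ by the commutator $3\lambda\big(\psi_{\le M}\prec Z^{(2)}_{\le M}-P_{\le M}(\psi\prec Z^{(2)})\big)$. It has frequency $\simeq M$ and size $\les M^{-3/2}$. The second-moment integrals that bound the components of $\mathfrak X$ converge with a power to spare \cite{MWX}. Our regularization multiplies their integrands by products of cutoffs, which differ from one by $O((\max_i|\xi_i|/M)^\kappa)$. Hypercontractivity gives the higher moments.

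Thus $N-N_M(\varphi)$ equals $\lambda(\wick{Z^3}-\wick{Z^3_{\le M}})$ up to a polynomially small term. The Gaussian field $W_M^3(Z)$ decorrelates in time at rate $M^2$. So for some $\gamma_1>0$,
\begin{equation}\label{eq:heatavg}
\Big\|\frac1s\int_0^s\jb{N-N_M(\varphi),h}\dd s'\Big\|_q\les(sM^2)^{-1/2}+M^{-\gamma_1}.
\end{equation}

Let $Y_s=\jb{\varphi(s)-\varphi(0),h}$. By \eqref{eq:heatavg} with $M=1/s$ and Corollary~\ref{cor:static}, $Y_s$ is the Brownian increment plus $O(s^{1-\eps})$. Time reversal gives
\[
\frac1{2s}\E\big[(f(\varphi(s))-f(\varphi(0)))Y_s\big]=-\frac1s\E[f(\varphi(0))Y_s].
\]
The left side tends to $\E_\mu\partial_hf$ as $s\to0$. On the right we insert the equation, replace $N$ by $N_{1/s}(\varphi)$, and replace $f(\varphi(0))$ by $f(\varphi(s'))$ inside the time integral. The last step costs $\les s^{1/2}$. Hence $\E_\mu\partial_hf=\lim_M\E_\mu[f\jb{Au+N_M(u),h}]$.

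The same replacement, with part 3 of Theorem~\ref{thm:sq} and \eqref{eq:heatavg}, gives for every $s\le1$
\[
|\E_\mu[f\jb{D_M(u),h}]|\les s^{1/2}\norm{\nabla f}_2+\big((sM^2)^{-1/2}+M^{-\gamma_1}\big)\norm f_2 .
\]
We choose $s=M^{-2+1/64}$ and sum over dyadic scales.
\end{proof}

\section{Time averages of Wick powers}\label{sec:avg}

Fix $n\in\{2,3\}$, $\Lambda\ge8M$, and $h\in L^2_{t,x}$ supported in a fixed compact set. For bounded $s$, define the corrector and its nonlinear drift by
\[
R(s,\vec u)=\int_s^\infty\jb{h(t),W^n_M(\lin_{t-s}\vec u)}\dd t,\qquad
Q(s,\vec u)=\jb{\partial_pR(s,\vec u),N_\Lambda(u)} .
\]
For $n=3$ we also put $Q_1=18\lambda\int_s^\infty\jb{h(t),\dM[\kC^2_{\le M}\kS_{\le M}](t-s)*u}\dd t$.

\begin{lemma}[Correctors]\label{lem:corr}
Under $\vec\mu$,
\begin{align*}
\norm R_q+\norm Q_q&\les M^{-1/2}\norm h_{L^2H^{-1/2}}&&\text{if }n=2,\\
\norm R_q+\norm{Q-Q_1}_q&\les M^{-1/2}\norm h_{L^2}&&\text{if }n=3.
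\end{align*}
\end{lemma}
\begin{proof}
With $z(t)=\lin_{t-s}\vec u$ and $Y(t)=\Cs_{t-s}N_\Lambda(u)$, we have
\[
Q=n\int_s^\infty\jb{h,\dM[\wick{z_{\le M}^{n-1}}Y_{\le M}]}\dd t .
\]
We apply Lemma~\ref{lem:compare}, and expand the Gaussian norm by the number of contractions between $z$ and $N_\Lambda(u)$.

\emph{No contraction.} Both $z$ and $Y$ are sums of two half-waves with spatial spectral density $\les\jb\xi^{-2}$. The operation $\dM$ forces one factor to have frequency $\simeq M$. The variance of this part of $Q$, and that of $R$, is therefore $\les\int|\widehat{\I_{t>s}h}|^2\,\sigma_M*\sigma^{*(n-1)}$. Lemma~\ref{lem:conv} gives the claim. If $n=2$ and $|\xi|\le1$, we use instead that the spatial spectral density of the product is $\les1/M$.

\emph{One contraction.} This produces the kernel $k_M=\kC_{\le M}\kS_{\le M}$. It is convolved with $\wick{u_{\le\Lambda}^2}$, which has spectral density $\lesssim\jb\zeta^{-1}$, or with the constant $c_\Lambda+m$. For $n=2$, Cauchy--Schwarz in time and \eqref{eq:sine1} bound the variance by $M^{-1}\norm h^2_{L^2H^{-1/2}}$.

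For $n=3$ there is one more factor $z$. If $\dM$ falls on the kernel, the variance is
\[
\les\norm h_{L^2}^2M^{-1}\sup_\xi\int_{|\zeta|\lesssim M}\jb\zeta^{-1}\jb{\xi-\zeta}^{-2}\dd\zeta\les M^{-1}\norm h^2_{L^2}.
\]
If $\dM$ falls on $z$, we sum \eqref{eq:sine1} over the scales $\gtrsim\jb\zeta$ to get $\norm{\mathcal F_xk_M(\cdot,\zeta)}^2_{L^2}\les\jb\zeta^{-1}$. We then use $\int_{\jb{\xi-\zeta}\simeq M}\jb\zeta^{-2}\jb{\xi-\zeta}^{-2}\dd\zeta\lesssim1/M$. The constant is the case $\zeta=0$ of the same estimates.

\emph{Two contractions.} These occur only for $n=3$, and give exactly $Q_1$.

\emph{Cumulant terms.} Suppose that $\kappa_4$ takes three legs from $\wick{u^3_{\le\Lambda}}$ and one from $z$. By Lemma~\ref{lem:cum}, at scale $M$ we get a function of time of the form
\[
\int_{\jb\eta\simeq M}\sin(2t\jb\eta)\,\omega(\eta)\dd\eta,\qquad|\omega(\eta)|\les\jb\eta^{-3}.
\]
Its $L^2_t$ norm is $\les M^{-1/2}$ by Plancherel. It enters exactly like the constant in the one-contraction case.

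Otherwise $n=3$, and $\kappa_4$ takes two legs from each factor. Let $\eta_1,\eta_2$ be the frequencies of $z$, let $\xi$ be that of the remaining leg $u$, and let $\eta_3=\xi-\eta_1-\eta_2$ be that of $\Cs$. Including the size $\jb\xi^{-1}$ of $u$, the weight is
\[
\lesssim\jb{\eta_1}^{-2}\jb{\eta_2}^{-2}\jb{\eta_1+\eta_2}^{-1}\jb{\eta_3}^{-1}\jb\xi^{-1}\lesssim\prod_{i=1}^3\jb{\eta_i}^{-2}.
\]
The time Fourier transform of the resulting symbol is dominated by $\sigma_M*\sigma*\sigma\les1/M$, on $|\tau|\lesssim M$. So its $L^2_t$ norm is $\les M^{-1/2}$.
\end{proof}

\begin{theorem}[Time averages]\label{thm:avg}
For a regular solution and $h$ as above,
\begin{align}
\norm{\jb{h,W^2_M(u)}}_q&\les M^{-1/2}\norm h_{L^2H^{-1/2}},\label{eq:avg2}\\
\norm{\jb{h,D_M(u)}}_q&\les M^{-1/2}\norm h_{L^2}+\min\big(\norm h_{L^2H^{-1}},M^{-1/2}\norm h_{H^1_{t,x}}\big).\label{eq:avg3}
\end{align}
The bounds are uniform under spatial translations.
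\end{theorem}
\begin{proof}
Take $\Lambda=M^{n_0}$ with $n_0$ large. The values of $P_{\le2M}e_\Lambda$ are $O(M^k\Lambda^{-\gamma})$ in $L^2(\mathbb P)$. They are $\les M^C$ in every $L^q(\mathbb P)$ by Corollary~\ref{cor:static}. By interpolation, they are smaller than any given power of $M$ in any given $L^q(\mathbb P)$, once $n_0$ is large.

The path $\vec u^\Lambda=(u,p-e_\Lambda)$ is differentiable, with derivative $(p,-Au-N_\Lambda(u))$. Along the linear flow, the total derivative of $R$ is $-\jb{h(s),W^n_M(u)}$. Apply the chain rule to $R(s,\vec u^\Lambda(s))$, starting at a time $t_0$ before the support of $h$. We obtain
\begin{equation}\label{eq:chain}
\jb{h,W^n_M(u)}=R(t_0,\vec u(t_0))-\int_{t_0}^\infty Q(s,\vec u(s))\dd s+\mathrm{Err}.
\end{equation}
Every term of $\mathrm{Err}$ contains a factor $P_{\le2M}e_\Lambda$, and its other factors are $\les M^C$. So $\mathrm{Err}$ is harmless, and Lemma~\ref{lem:corr} gives \eqref{eq:avg2}.

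Now $D_M(u)$ is $\lambda W^3_M(u)+(\dM c_M)u_{\le8M}$ plus a linear term at frequency $\simeq M$. The latter contributes $\les M^{-1}\norm h_{L^2}$. The second term and $-\lambda\int Q_1\dd s$ add up to $\int\jb{\ell_Mh(s),u_{\le8M}(s)}\dd s$. We conclude by Lemma~\ref{lem:corr}, Corollary~\ref{cor:static} and \eqref{eq:sine3}.
\end{proof}

From now on $z(t)=\lin_t\vec u(0)$ is the linear part of a regular solution, and $v=u-z$.

\begin{lemma}[Pathwise bounds]\label{lem:path}
Almost surely,
\begin{gather}
\norm{\chi z_K}_{L^\infty}\les K^{1/2},\qquad\norm{\chi v_K}_{L^\infty}\les1,\qquad\norm{\chi v_K}_{X^{1/2,1-b}}\les K^{1/2},\label{eq:zv}\\
\norm{P_K\chi D_M(u)}_{X'}\les\min(KM^{-1/2}+1,\ K^2M^{-1/8}),\label{eq:force}\\
\norm{P_K\chi(W^2_M(u)f_L)}_{X'}\les\min\big(1,(K\vee L)/M\big)^{1/2}\norm f_X .\label{eq:white}
\end{gather}
The last bound also holds for $W_M^2(z)$. The constants grow more slowly than any power when $\chi$ is translated in space.
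\end{lemma}
\begin{proof}
The bound on $z$ is in Corollary~\ref{cor:static}. We have
\[
v(t)=-\int_0^t\Cs_{t-s}N_\Lambda(u)\dd s+\int_0^t\Cc_{t-s}e_\Lambda\dd s .
\]
For $\Lambda$ a large power of $K$, the second term contributes $O(1)$ to $v_K$. In the first term, the kernel $h$ of $\I_{[0,t]}P_K\Cs_{t-\cdot}$ decays rapidly outside a bounded set. It satisfies $\norm h_{L^2}\lesssim K^{1/2}$ and $\norm h_{L^2H^{-1}}\lesssim K^{-1/2}$. We sum \eqref{eq:avg3} over $K\lesssim M\le\Lambda$ to get the $L^\infty$ bound on $v_K$.

For \eqref{eq:force}, apply \eqref{eq:avg3} with $h=\chi e^{i(\tau t+\xi\cdot x)}$. Each Fourier coefficient with $\jb\xi\simeq K$ has size $\les M^{-1/2}+K^{-1}$, and the weight of $X'$ has total mass $\les K^2$. This is the first bound. For the second, use the $H^1$ alternative on modulations at most $M^{1/4}$. On larger modulations use $\norm{P_K\chi D_M(u)}_{L^2}\les K^{3/2}$. Summing \eqref{eq:force} over $M\gtrsim K$ gives the last bound in \eqref{eq:zv}.

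Corollary~\ref{cor:static} gives $\norm{P_{K'}\chi W^2_M(u)}_{L^\infty}\les K'^{3/2}M^{-1/2}$, and only $K'\lesssim M$ matters. With \eqref{eq:trivial}, this proves \eqref{eq:white} for $K\simeq L$. By duality it remains to consider $L\ll K\lesssim M$. Let the test function and $f$ have modulations $H_1$ and $H_2$, and put $H_0=L+H_1+H_2$. Only the part of $\chi W^2_M(u)$ with frequency $\simeq K$ and modulation $\lesssim H_0$ contributes. By \eqref{eq:avg2}, its supremum is $\les KH_0^{1/2}M^{-1/2}$. Its contribution is thus
\[
\les KH_0^{1/2}M^{-1/2}(KLH_1H_2)^{-1/2}\lesssim(K/M)^{1/2}.
\]
For $z$ we use the bound on $R$ in place of \eqref{eq:avg2}. The last claim holds because the moment bounds are translation invariant.
\end{proof}

By \eqref{eq:force}, $N(u)=\sum_MD_M(u)$ converges almost surely, and $v=-\int_0^t\Cs_{t-s}N(u)\dd s$.

\section{Uniqueness for NLW}\label{sec:unique}

\subsection{Linear part}

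The potential $\wick{z^2}$ gains no power of the frequency as an operator from $X$ to $X'$. The obstruction is that $zf$ can have a large low-frequency part. We first isolate this obstruction.

\begin{lemma}[Random operators]\label{lem:op}
Almost surely,
\begin{equation}\label{eq:three}
\norm{P_K\chi(z_{\le M}f_L)}_{X'}\les(K\wedge L)^{-1}\norm f_X .
\end{equation}
If $J^2\le K\wedge L$, then also
\begin{equation}\label{eq:four}
\big\|P_K\chi\big(\wick{z^2_{\le M}}f_L-2z_{\le M}P_{\le J}(z_{\le M}f_L)\big)\big\|_{X'}\les J^{-1}\norm f_X .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:compare} we may take $z$ Gaussian. We may also restrict to modulations at most $\Lambda^C$, and assume that $K\wedge L$ is large.

We use the iterated noncommutative Khintchine inequality \cite{HP}; see also \cite{DNY,BLNH}. After decoupling, it bounds the moments of the Schatten $q$-norm of an operator-valued Gaussian chaos by the largest Schatten $q$-norm of its flattenings. A flattening assigns each Gaussian index to either the input or the output. The Hilbert--Schmidt norms are polynomial in $\Lambda$. Taking $q$ large, we only need to bound the operator norms of the flattenings, and we do so by Schur's test.

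Let $g$ be the test function at frequency $K$. Each Gaussian index carries the measure $\sigma$. The index of $g$ carries $\nu_K=\jb\xi^{-1}\jb{|\tau|-\jb\xi}^{-2b}\I_{\jb\xi\simeq K}$, and that of $f$ carries $\nu_L$. The measure $\nu_K$ is dominated by a superposition of translates of $K\sigma_K$ in $\tau$, with total weight $\les1$. Hence Lemma~\ref{lem:conv} gives
\[
\nu_K\lesssim K^{-1},\qquad\sigma*\nu_K\les|\xi|^{-1},\qquad\sigma*\sigma*\nu_K\les1 .
\]

For \eqref{eq:three}, the kernel is bounded by $|\hat\chi|$ evaluated at the sum of the three frequencies. If $f$ is alone on its side, both Schur integrals are $\les1/L$. If $g$ is alone, both are $\les1/K$.

In \eqref{eq:four}, the mean is $\chi$ times a Fourier multiplier of size $J^3L^{-2}$. It contributes $\lesssim(J/L)^3$. The second chaos has a kernel bounded by $|\hat\chi|$ times
\[
\big|1-\varrho((\xi_1+\xi_f)/J)-\varrho((\xi_2+\xi_f)/J)\big| .
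\]
If $f$ is alone on its side, the Schur integrals are $\les1$ and $\lesssim1/L$, so the norm is $\les L^{-1/2}$. Likewise it is $\les K^{-1/2}$ if $g$ is alone.

The other two flattenings are symmetric, so consider $(f,1)$ against $(g,2)$. On $|\xi_1+\xi_f|\ge J$, both Schur integrals are $\les1/J$. On $|\xi_1+\xi_f|<J$, the kernel vanishes unless $|\xi_2+\xi_f|\le2J$. In each Schur integral the Gaussian frequency is then confined to a ball of radius $3J$, with $\sigma$-mass $\lesssim J^3L^{-2}$. These integrals are thus $\lesssim(J/(K\wedge L))^3$. All of these bounds are $\les1/J$.
\end{proof}

The next lemma treats interactions that leave the low frequencies and return to them. We write $\wick{z^2}=\sum_MW^2_M(z)$.

\begin{lemma}[Loops]\label{lem:loop}
There is $\delta_0\in(0,1/10)$ such that the following holds almost surely. Let $n,n'\in\{1,2\}$ and $M\le L^2$. Let $h,\phi\in L^2_{t,x}$ have spatial frequencies $\lesssim L^{\delta_0}$. Then
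\begin{multline*}
\big\langle\chi_1h\,\wick{z^{n'}_{\le M}},\,P_{\le M}P_L\Duh(\chi_2\phi\,\wick{z^n})\big\rangle\\
=2\cdot\I_{n=n'=2}\big\langle\chi_1h,(\kC_{\le M}^2P_L\kS_{\le M})\star(\chi_2\phi)\big\rangle+O\big(L^{-1/4}\norm h_{L^2}\norm\phi_{L^2}\big).
\end{multline*}
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:static} we may truncate $\wick{z^n}$ at frequency $L^8$. Expand $h(t)$ and $\phi(t')$ in spatial plane waves. We bound the Hilbert--Schmidt norm of the error by Lemma~\ref{lem:compare}. The plane waves cost at most $L^{C\delta_0}$. It therefore suffices to show that, for fixed waves and fixed $t'$, the error has $L^2$ norm $\les L^{-1/2+C\delta_0}$ in $t$ and in probability.

The factors have spectral densities $\lesssim\jb\xi^{-1}$. So the term with no contraction has variance $\lesssim\int_{\jb\xi\simeq L}\jb\xi^{-2}L^{-2}\dd\xi\lesssim1/L$.

One contraction produces the kernel in \eqref{eq:sine2}. Unless $n=n'=2$, its frequency satisfies $|\zeta|\lesssim L^{\delta_0}$, and the claim follows. If $n=n'=2$, the two remaining factors $z$ give the variance
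\[
\les L^{C\delta_0}\int\jb\zeta^{-4}\big(L^{-1}+\min(1,\jb\zeta^2/L^2)\big)\dd\zeta\lesssim L^{-1+C\delta_0}.
\]

Two contractions give the stated main term.

The cumulant term occurs for $n=n'=2$. Integrating over the two legs at time $t'$ gives a factor $O(1/L)$, and $\Cs$ gives another. The time Fourier transform in $t$ is then dominated by $\sigma_L*\sigma*\sigma\les\min(1/L,1/|\tau|)$. Its $L^2$ norm is $\les L^{-1/2}$.
\end{proof}

\subsection{Regularity of the difference}

Let $u$ and $u'$ be as in Theorem~\ref{thm:unique}, and let $\Gamma$ be the open cone. In the rest of this section the argument is pathwise, and all cutoffs are supported in $\Gamma$. The linear parts agree in $\Gamma$. We put
\[
w=u-u',\qquad y=v+v',\qquad F_*=-N(u)+N(u').
\]
In $\Gamma$ we have $w=v-v'=\int_0^t\Cs_{t-s}F_*\dd s$. The identity $u^2+uu'+u'^2=\frac32(u^2+u'^2)-\frac12w^2$ gives
\begin{equation}\label{eq:diff}
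N_M(u)-N_M(u')=\big(V_M+c_M+m-\tfrac\lambda2w_{\le M}^2\big)w_{\le M},
\end{equation}
where
\[
V_M=\tfrac{3\lambda}2\big(\wick{u_{\le M}^2}+\wick{(u'_{\le M})^2}\big)\eqqcolon3\lambda\wick{z^2_{\le M}}+U_M .
\]
Thus $V_M$ involves each solution separately, and \eqref{eq:white} holds for $\dM V_M$ and $\dM U_M$. By \eqref{eq:zv}, we have $|U_M-3\lambda z_{\le M}y_{\le M}|\les1$ on compact subsets of $\Gamma$.

\begin{lemma}[Nonlinear part of the potential]\label{lem:U}
We have
\begin{equation}\label{eq:U1}
\norm{P_K\chi(U_Mf_L)}_{X'}\les(K\wedge L)^{-1/4}\norm f_X .
\end{equation}
If $\delta\ll\delta_0$ is fixed, $M\gtrsim K$, and $g$ has spatial frequencies $\lesssim K^\delta$, then
\begin{equation}\label{eq:U2}
\norm{P_K\chi\,g\,(U_M-3\lambda z_{\le M}y_{\le K^{\delta_0}})}_{X'}\les K^{-\delta_0/4}\norm g_X .
\end{equation}
\end{lemma}
\begin{proof}
For $\dM U_M$ we have the bound $((K\vee L)/M)^{1/2}$ from \eqref{eq:white}, and the bound $(M/KL)^{1/2}$ from \eqref{eq:trivial}. Their geometric mean gives \eqref{eq:U1}.

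In \eqref{eq:U2}, the increments with $M>K^{1+\delta_0}$ contribute $\les K^{-\delta_0/2}$ by \eqref{eq:white}. So we may assume $M\le K^{1+\delta_0}$. The bounded part of $U_M$ contributes $\les K^{-1/2}$. It remains to treat $z_{\le M}y_Lg$ for $K^{\delta_0}<L\lesssim M$.

Expand $g$ in spatial plane waves, and use $H^b_t\cdot H^{1-b}_t\subset H^b_t$ and \eqref{eq:zv}. This gives $\norm{\chi y_Lg}_X\les K^{C\delta}L^{1/2}\norm g_X$. By \eqref{eq:three}, the contribution is $\les K^{C\delta}L^{1/2}(K\wedge L)^{-1}\lesssim K^{C\delta-\delta_0/2}$.
\end{proof}

\begin{theorem}[Gain of half a derivative]\label{thm:reg}
For all cutoffs in $\Gamma$,
\[
\norm{P_K\chi F_*}_{X'}+\norm{P_K\chi w}_{X^{1/2,1-b}}\les1 .
\]
\end{theorem}
\begin{proof}
The bound on $w$ follows from that on $F_*$ with a larger cutoff, by finite speed of propagation for the linear equation. By \eqref{eq:force}, both terms are $\les K^{x}$ with $x=1/2$. We show that any exponent $0<x\le1/2$ can be improved to $9x/10$. Iteration then proves the theorem.

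Let $M=K^{2-9x/5}$. By \eqref{eq:force}, replacing $N$ by $N_M$ in both solutions costs $\les K^{9x/10}$. We now use \eqref{eq:diff}. The terms other than $V_Mw_{\le M}$ have potentials of size $\les1$, and contribute $\les1$ by \eqref{eq:trivial}.

Decompose $w_{\le M}$ into dyadic blocks $f_L$. The blocks with $L\le K^{3/4}$ contribute $\les K^{3x/4}$ by \eqref{eq:white}. For $L>K^{3/4}$ we apply \eqref{eq:U1}, and \eqref{eq:four} with $J=K^{1/4}$. Apart from the term $6\lambda z_{\le M}P_{\le J}(z_{\le M}f_L)$, these blocks contribute
\[
\les K^{-3/16}M^x\le K^{9x/10}.
\]
The last inequality holds since $\frac95x^2-\frac{11}{10}x+\frac3{16}>0$ for all $x$.

For the remaining term, put $B(f,g)=P_{\le J}(f_{\le M}\cdot P_Lg_{\le M})$. Only inputs of frequency $\simeq L$ matter. Since $2z=u+u'-y$ in $\Gamma$,
\[
2B(z,w)=\big[B(u,u)-B(u',u')\big]+\big[B(u',w)-B(w,u')\big]-B(y,w).
\]
We bound the three terms in $L^2$ on compact subsets of $\Gamma$. By Lemma~\ref{lem:compare}, both $B(u,u)$ and $B(u',u')$ differ from the same constant by $\les J^{3/2}L^{-1/2}\le1$. The second bracket has a smooth symbol of size $O(J/L)$, so it is $\les(J/L)L^{1/2}\le1$. The last term is $\les1$ by \eqref{eq:zv}. Hence
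\[
\norm{P_K\chi(z_{\le M}B(z,w))}_{X'}\lesssim K^{-1/2}\sum_{K'\simeq K}\norm{\chi z_{K'}B(z,w)}_{L^2}\les1 .\qedhere
\]
\end{proof}

Interpolating this with \eqref{eq:zv} shows that $w_{\le M}\to w$ in $L^\infty_tL^{12}_x$, locally in $\Gamma$. In particular, $Y=m-\frac\lambda2w^2$ is locally in $L^\infty_tL^6_x$.

\subsection{Fixed-point iteration}

Fix $R'<R$ and let $\Gamma_0=\{|x-x_0|<R'-t\}$. Choose cutoffs $\chi,\chi'$ in $\Gamma$ such that $\chi=1$ near $\overline{\Gamma_0}\cap\{t\ge0\}$ and $\chi'=1$ near the support of $\chi$. Fix exponents
\[
\delta\ll\delta_0,\qquad c=\delta^2/4,\qquad\theta\ll\delta^3 .
\]
We take $b$ so close to $1/2$ that the losses hidden in $\les$ have exponents much smaller than $\delta\theta$. We may assume that this remains true for some smaller value $b_0<b$.

\begin{definition}[Controlled forcings]\label{def:D}
The space $\Dc$ consists of pairs $(F,g)$ of distributions supported in $\{t\ge0\}\cap\operatorname{supp}\chi'$ such that, for every $K$,
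\begin{equation}\label{eq:controlled}
F_K=-P_K\chi\big(3\lambda\wick{z^2}g_{\le K^\delta}+z\phi_K\big)+F_K^\sharp .
\end{equation}
Here $\phi_K$ has spatial frequencies at most $8K^{\delta_0}$, and
\[
\norm{g_K}_X\le DK^{3\theta},\qquad\norm{\phi_K}_{L^2}\le DK^\theta,\qquad\norm{F^\sharp_K}_{X'}\le DK^{-c}.
\]
The norm of $(F,g)$ is the infimum of such $D$.
\end{definition}

The products are defined by \eqref{eq:white} and \eqref{eq:zv}. These bounds also show that $f=\chi'\Duh F$ satisfies
\begin{equation}\label{eq:fbound}
\norm{f_K}_{X^{1/2,1-b}}\lesssim DK^{2\theta}.
\end{equation}
Sharp time cutoffs commute with every operation in \eqref{eq:controlled}, so they are uniformly bounded on $\Dc$.

\begin{lemma}[Expansion of the product]\label{lem:expand}
Let $f$ be supported in $\operatorname{supp}\chi'$, with $\norm{f_L}_X\le L^{2\theta}$ for all $L$. Put $M_0=K^{2/\delta}$ and $J=K^{\delta^2}$. Then
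\[
P_K\chi(V_{M_0}f_{\le M_0})=P_K\chi\big(3\lambda\wick{z^2}f_{\le K^\delta}+z\phi_K\big)+O_{X'}(K^{-2c}),
\]
where
\begin{equation}\label{eq:phi}
\phi_K=3\lambda\,y_{\le K^{\delta_0}}f_{\le K^\delta}+6\lambda\sum_{L>K^\delta}P_{\le J}(z_{\le M_0}P_Lf_{\le M_0}).
\end{equation}
\end{lemma}
\begin{proof}
For $f_{\le K^\delta}$, use \eqref{eq:U2}, and remove the cutoff from $\wick{z^2_{\le M_0}}$ by \eqref{eq:white}. For the blocks with $L>K^\delta$, use \eqref{eq:U1} and \eqref{eq:four}. The errors are $\les(K^{-\delta_0/4}+K^{-\delta/4}+K^{-\delta^2})M_0^{2\theta}$, which is $O(K^{-2c})$.
\end{proof}

\begin{lemma}[Boundedness and contraction]\label{lem:T}
For $(F,g)\in\Dc$ and $f=\chi'\Duh F$, the limit in
\[
\mathcal T(F,g)=\Big(-\chi\lim_{M\to\infty}\big(V_Mf_{\le M}+c_M\chi g\big)-\chi Yf,\ f\Big)
\]
exists in the sense of distributions. The operator $\mathcal T$ is bounded on $\Dc$. There is $\kappa>0$ such that $\norm{\I_I\mathcal T}\lesssim|I|^\kappa$ for all time intervals $I$.
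\end{lemma}
\begin{proof}
Let $(F,g)$ have norm one.

\emph{Step 1: the resonant product.} For $J\lesssim L^{\delta_0}$ we claim that
\begin{equation}\label{eq:res}
\norm{P_{\le J}(z_{\le M}P_Lf_{\le M})}_{L^2}\les L^{-c}.
\end{equation}
Only frequencies $\simeq L$ of $z$ matter, so we may assume $M\le L^2$. Commuting the projections with $\chi'$ gains a derivative. We may thus replace $f_L$ by $\chi'\Duh F_L$ and insert \eqref{eq:controlled}. The term $F_L^\sharp$ contributes $\les L^{1/2}L^{-1/2}L^{-c}$ by \eqref{eq:zv}. The other two terms contribute $O(L^{\theta-1/4})$, by duality and Lemma~\ref{lem:loop} with $n'=1$.

\emph{Step 2: the truncated product.} By \eqref{eq:fbound}, Lemma~\ref{lem:expand} applies to $f$. In \eqref{eq:phi} we have $J\le L^\delta$, so \eqref{eq:res} gives $\norm{\phi_K}_{L^2}\les1$. The term $P_K(c_{M_0}\chi^2g)$ is $\les K^{3\theta-1}$ in $X'$. Since $H^{1/4}\subset L^{12/5}$, we also have $\norm{P_K(\chi Yf)}_{X'}\lesssim K^{-1/4}\norm f_{L^2H^{1/4}}$.

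\emph{Step 3: the increments.} Let $M>M_0$ be large, so that $K\le M^{\delta/2}$. Let $h$ have frequency $\simeq K$ and $\norm h_X=1$. We claim that
\begin{equation}\label{eq:incr}
\big|\jb{\chi h,\ \dM[V_Mf_{\le M}]+(\dM c_M)\chi g}\big|\lesssim M^{-c/2}.
\end{equation}
Put $L_0=M^{9/10}$. The part $f_{\le L_0}$ is multiplied by $\dM V_M$. It contributes $\les M^{2\theta-1/20}$ by \eqref{eq:white}. For $L_0<L\lesssim M$ and $M'\in\{M,M/2\}$, we estimate $\jb{\chi hV_{M'},P_Lf_{\le M'}}$. Note that $K\ll L^\delta$.

Consider first $U_{M'}$. By \eqref{eq:U2} we may replace it by $3\lambda z_{\le M'}y_{\le L^{\delta_0}}$. The function $\chi hy_{\le L^{\delta_0}}$ has frequency $\lesssim L^{\delta_0}$ and $L^2$ norm $\les1$. By \eqref{eq:res}, this part is $\les L^{-c}$.

In the part with $3\lambda\wick{z^2_{\le M'}}$, replace $f_L$ by $\Duh F_L$ and insert \eqref{eq:controlled}. The term $F^\sharp_L$ contributes $\les L^{-c}$ by \eqref{eq:white}. By Lemma~\ref{lem:loop}, the other two terms give
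\[
-18\lambda^2\big\langle\chi h,(\kC^2_{\le M'}P_L\kS_{\le M'})\star(\chi g_{\le L^\delta})\big\rangle+O(L^{\theta-1/4}).
\]
Convolution preserves spatial frequencies and $K\ll L^\delta$. So we may replace $g_{\le L^\delta}$ by $g$.

We sum these main terms over $L>L_0$ and take the difference in $M'$. The resulting kernel is
\[
\dM[\kC_{\le M}^2\kS_{\le M}]-\dM[\kC^2_{\le M}]\,\kS_{\le L_0}.
\]
By Lemma~\ref{lem:conv}, the second kernel restricted to a time interval is a multiplier of size $\les L_0/M$. The first combines with the counterterm to give $\jb{\ell_M(\chi h),\chi g}$. Interpolation in \eqref{eq:sine3} bounds this by
\[
\les KM^{-1/8}\norm{\chi h}_{H^{1/4}_{t,x}}\norm g_{L^2}\lesssim KM^{-1/8}.
\]
This proves \eqref{eq:incr}.

Summing \eqref{eq:incr} over $M>M_0$ gives $O(K^{-2c})$. So the limit exists at each frequency $K$. The partial sums are bounded polynomially in $K$, uniformly in $M$, so the limit exists as a distribution. It has the form \eqref{eq:controlled} with $f$ in place of $g$.

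\emph{Step 4: short intervals.} The preceding estimates also bound the new remainder in $X^{-1/2,-b_0}$. Multiplication by $\I_I$ therefore gains a power of $|I|$ in the remainder. By \eqref{eq:fbound}, it does so in $f$ as well. The new $\phi_K$ is $O(K^{\theta/2})$, which is a gain when $K\ge|I|^{-\kappa_1}$. For $K<|I|^{-\kappa_1}$ we move $\I_IP_K\chi(z\phi_K)$ into the remainder. Its $X'$ norm is at most a positive power of $|I|$ times $K^\theta$, which suffices if $\kappa_1$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $\mathbf w=\I_{t>0}(\chi F_*,\chi'w)$. We first check that $\mathbf w\in\Dc$. The second component is bounded by Theorem~\ref{thm:reg}. In the first, the second bound in \eqref{eq:force} lets us replace $N$ by $N_{M_0}$, at cost $O(K^{-2c})$. We then use \eqref{eq:diff} and Lemma~\ref{lem:expand} with $f=\I_{t>0}\chi'w$. The terms of \eqref{eq:diff} other than $V_{M_0}$ contribute $\les K^{-1/2}$. By Theorem~\ref{thm:reg} and \eqref{eq:zv}, the function \eqref{eq:phi} has $L^2$ norm $\les1$. Thus $\mathbf w\in\Dc$.

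The operator $\mathcal T$ is causal: if $(F,g)$ vanishes on $\Gamma_0$, then so does $\mathcal T(F,g)$. Indeed, $\Gamma_0$ contains the past light cone of each of its points, so $f$ vanishes there. Then $V_Mf_{\le M}$ is negligible on compact subsets of $\Gamma_0$. The same reasoning and \eqref{eq:diff} show that $\mathbf w-\mathcal T\mathbf w$ vanishes on $\Gamma_0$.

Split the time support into finitely many intervals with $\norm{\I_I\mathcal T\I_I}\le1/2$. In this decomposition $\mathcal T$ is block triangular, so $\norm{\mathcal T^n}\to0$. In the identity
\[
\mathbf w=\sum_{j<n}\mathcal T^j(\mathbf w-\mathcal T\mathbf w)+\mathcal T^n\mathbf w,
\]
the sum vanishes on $\Gamma_0$ and the last term tends to zero. Hence $w=0$ on $\Gamma_0\cap\{t>0\}$. We let $R'\uparrow R$ along a sequence, and reverse time to treat $t<0$.
\end{proof}

\section{Global invariance of NLW}\label{sec:global}

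\subsection{Construction of a stationary solution}

We first add viscosity, and then remove it using the correctors of Section~\ref{sec:avg}.

\begin{lemma}[Viscous solutions]\label{lem:visc}
For $0<\vartheta\le1$ there is a stationary continuous process $(u,p)$ with one-time law $\vec\mu$ and an adapted cylindrical Brownian motion $W$ such that
\begin{equation}\label{eq:visc}
u(t)-u(0)=\int_0^tp\dd s+\vartheta\big(p(t)-p(0)\big)+\sqrt{2\vartheta}\,W(t).
\end{equation}
For $|t-s|\le1$, its residual satisfies
\begin{equation}\label{eq:kv}
\norm{\jb{e_M(t)-e_M(s),h}}_2\lesssim\big(\vartheta^{-1/2}M^{-63/64}+M^{-\gamma}\big)\norm h_{W^{k,1}} .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi_n$ project onto the first $n$ Hermite functions. Put $\mathsf u=\Pi_nu+n^{-1}g$, where $u\sim\mu$ and $g$ is an independent standard Gaussian vector in the range of $\Pi_n$. Then $\mathsf u$ has a smooth positive density $r_n$. The score $s_n=-\nabla\log r_n=n\E[g\mid\mathsf u]$ has all moments. Consider
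\[
\mathrm d\mathsf u=(\mathsf p-\vartheta s_n(\mathsf u))\dd t+\sqrt{2\vartheta}\dd W,\qquad\mathrm d\mathsf p=-s_n(\mathsf u)\dd t .
\]
The product of $r_n$ and the standard Gaussian is infinitesimally invariant, and the drift is integrable with respect to it. So this diffusion does not explode and has a stationary version. Its time reversal is obtained by changing the sign of $\mathsf p$.

Let $\Theta(\mathsf u)=\jb{s_n(\mathsf u),h}-\E[\jb{Au+N_M(u),\Pi_nh}\mid\mathsf u]$. Lemma~\ref{lem:ibp}, applied for fixed $g$, gives
\[
|\E[f\Theta]|\lesssim\norm{\Pi_nh}_{W^{k,1}}\big(M^{-63/64}\norm{\nabla f}_2+M^{-\gamma}\norm f_2\big).
\]
Let $\mathcal L=\Delta-s_n\cdot\nabla$ act in the variable $\mathsf u$, and solve $f-\vartheta\mathcal Lf=\Theta$. Testing with $f$ bounds $\norm f_2+\vartheta^{1/2}\norm{\nabla f}_2$ by the right side of \eqref{eq:kv}, with $\Pi_nh$ in place of $h$. Add It\^o's formulas for $f$ along the process and along its reversal. The terms $\mathsf p\cdot\nabla f$ cancel. Hence $2\vartheta\int_s^t\mathcal Lf$ is a sum of two martingale increments, each with variance $2\vartheta|t-s|\norm{\nabla f}_2^2$. The same bound therefore holds for $\norm{\int_s^t\Theta}_2$.

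Choose $M$ to be a large negative power of $|t-s|$ and use Corollary~\ref{cor:static}. We get $\norm{\jb{\mathsf p(t)-\mathsf p(s),h}}_2\lesssim_{\vartheta,h}|t-s|^{3/4}$. Since $(\mathsf u,\mathsf p)$ satisfies \eqref{eq:visc}, every coordinate process is tight by Kolmogorov's criterion. By Mitoma's theorem, so are the distribution-valued processes. Take a weak limit as $n\to\infty$. Its one-time law is $\vec\mu$. For fixed $M$, the conditional expectation in $\Theta$ differs from $\jb{A\mathsf u+N_M(\mathsf u),h}$ by $o(1)$ in $L^2$. This gives \eqref{eq:kv}.
\end{proof}

\begin{lemma}[Uniform rate]\label{lem:rate}
There are $\gamma_0,k>0$ such that, uniformly in $\vartheta$ and for $|t-s|\le1$,
\[
\norm{\jb{e_M(t)-e_M(s),h}}_2\lesssim M^{-\gamma_0}\norm h_{W^{k,1}} .
\]
\end{lemma}
\begin{proof}
Fix $\gamma_0<\min(\gamma,1/64)$, and let $B_\vartheta$ be the best constant in this inequality. It is finite by \eqref{eq:kv}. Since
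\[
e_M(t)-e_M(s)=-\sum_{M'>M}\int_s^tD_{M'}(u),
\]
it suffices to estimate $\int_s^t\jb{h,D_M(u)}$. By a partition of unity we may take $h$ normalized and supported in a unit ball. If $\vartheta\ge M^{-31/16}$, then \eqref{eq:kv} gives the bound $O(M^{-\gamma_0})$.

Suppose that $\vartheta<M^{-31/16}$, and put $\tau=M^{-1/4}$. Split $\I_{[s,t]}h$ into $O(1/\tau)$ smooth pieces $h_j$, each supported in a time interval of length $O(\tau)$, and two end pieces. The end pieces contribute $\les\tau$ by Corollary~\ref{cor:static}. The others satisfy $\norm{h_j}_{L^2}\lesssim\tau^{1/2}$ and $\norm{h_j}_{H^1}\lesssim\tau^{-1/2}$.

For each $h_j$ we repeat the proof of Theorem~\ref{thm:avg} on its time interval. We use $\Lambda=M^{n_0}$ and the path $(u-\vartheta e_\Lambda,p-e_\Lambda)$, with $e_\Lambda$ started at the beginning of that interval. This path is a semimartingale. The terms already estimated there add up to $\les\tau^{-1}M^{-1/2}=M^{-1/4}$. It\^o's formula adds to \eqref{eq:chain} the terms
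\[
\sqrt{2\vartheta}\int\jb{\partial_uR,\mathrm dW}-\vartheta\int\Big(\jb{Au,\partial_uR}-\operatorname{tr}\partial_u^2R+\jb{N_\Lambda(u),\partial_uR}\Big)\dd s .
\]

Under $\vec\nu$, the polynomial $R$ lies in the third chaos, has frequencies $\lesssim M$, and has norm $\les M^{-1/2}\tau^{1/2}$. Lemma~\ref{lem:compare} therefore bounds $\norm{\partial_uR}_{L^2_x}$ by $M^{1/2}\tau^{1/2}$. It bounds the cubic polynomial $\jb{Au,\partial_uR}-\operatorname{tr}\partial^2_uR$ by $M^{3/2}\tau^{1/2}$. Since $|P_{\le2M}N_\Lambda(u)|\les M^{3/2}$, the last pairing is $\les M^2\tau^{1/2}$. Summed over $j$, the new terms are
\[
\les\vartheta^{1/2}M^{1/2}+\vartheta M^2\tau^{1/2}\lesssim M^{-1/16}.
\]

Each term of $\mathrm{Err}$ contains a factor $P_{\le2M}e_\Lambda$. We bound this factor in $L^4(\mathbb P)$ by interpolating between $L^2$ and $L^8$. This gives $\norm{\mathrm{Err}}_2\les M^C(B_\vartheta\Lambda^{-\gamma_0})^{1/3}$, with $C$ independent of $n_0$. For large $n_0$ we conclude that $B_\vartheta\le C+CB_\vartheta^{1/3}$. Hence $B_\vartheta$ is bounded.
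\end{proof}

\subsection{Proof of invariance}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:rate} and Corollary~\ref{cor:static} give $\norm{\jb{p(t)-p(s),h}}_2\lesssim_h|t-s|^{3/4}$, uniformly in $\vartheta$. The viscous processes are therefore tight. By \eqref{eq:visc} and Fatou's lemma, any weak limit as $\vartheta\to0$ is a stationary regular solution with one-time law $\vec\mu$.

We now use the argument of Yamada and Watanabe \cite{YW}. Take two copies of this solution that have the same initial data and are conditionally independent given that data. Both are regular, so they coincide by Theorem~\ref{thm:unique}. The conditional law of the path given $\vec u(0)$ is thus a point mass. This defines $\Phi_t$, which preserves $\vec\mu$ by construction.

If $\vec u$ is any regular solution, then $\Law(\vec u(0))\le C\vec\mu$. Hence $t\mapsto\Phi_t\vec u(0)$ is also regular, and it equals $\vec u$ by Theorem~\ref{thm:unique}. Applied to a time shift of the stationary solution, this gives the group property.

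For part 4, take instead two copies that share the data on $B(x_0,R)$ and are conditionally independent given this restriction. They agree in the cone by Theorem~\ref{thm:unique}. So the solution in the cone is a measurable function of the restricted data.

Finally, the mild formulation and the convergence of $N_M(u)$ were shown after Lemma~\ref{lem:path}. Each $z_K$ and $v_K$ is continuous. The bounds \eqref{eq:zv}, with their subpolynomial growth in space, then give the regularity claimed in part 1.
\end{proof}

\end{document}
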